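\documentclass[a4paper,11pt,notitlepage]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\im}{\mathop{\mathrm{Im}}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\spec}{\mathop{\mathrm{spec}}}
\newcommand{\Lip}{\mathop{\mathrm{Lip}}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\title{Dimension and absolute continuity of the eigenvalue distribution of random non-Hermitian Jacobi matrices}
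\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be the limiting eigenvalue distribution of Jacobi matrices with bounded i.i.d.\ complex coefficients, $h$ the entropy of the coefficients and $\gamma$ the Lyapunov exponent. We prove that, off at most two lines, $\mu$ has local dimension $\min(2,h/\gamma)$, is absolutely continuous where $2\gamma<h$ and is singular where $2\gamma>h$. On the two lines the dimension is $\min(1,h/\gamma)$ and the transition occurs at $\gamma=h$. No smoothness, smallness or arithmetic condition is imposed. The result covers the Feinberg--Zee random sign matrix and the real and complex Anderson--Bernoulli models at every coupling.
\end{abstract}

\section{Introduction}\label{sec1}

Given complex numbers $a_j\neq0$ and $b_j$, consider the equation
\begin{equation}\label{eq}
a_jf_{j-1}+b_jf_j+f_{j+1}=zf_j .
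\end{equation}
It has a non-zero solution with $f_0=f_{n+1}=0$ exactly when $z$ is an eigenvalue of
\[
J_n=\begin{pmatrix} b_1&1&&\\ a_2&b_2&\ddots&\\ &\ddots&\ddots&1\\ &&a_n&b_n\end{pmatrix}.
\]
A tridiagonal matrix with superdiagonal $c_j\ne0$ is similar to one of this form, with $c_{j-1}a_j$ in place of $a_j$. We use the transfer matrices
\[
g_j=|a_j|^{-1/2}\begin{pmatrix}0&a_j\\-1&z-b_j\end{pmatrix},\qquad G_n=g_1g_2\cdots g_n .
\]
The matrix $g_j$ sends $(f_{j+1},f_j)$ to a multiple of $(f_j,f_{j-1})$, and $|\det g_j|=1$. The lower right entry of $G_n$ is $\det(z-J_n)\prod_{j\le n}|a_j|^{-1/2}$. Our standing assumptions are:
\begin{itemize}
\item[\bf A1] The pairs $\omega_j=(a_j,b_j)$, $j\in\mathbb Z$, are i.i.d.
\item[\bf A2] The support $\Sigma$ of their law is a compact subset of $(\C\setminus\{0\})\times\C$.
\item[\bf A3] $\Sigma$ is not a single point.
\end{itemize}

Goldsheid and Khoruzhenko \cite{GK} proved, under weaker assumptions, that the normalized eigenvalue counting measure $\mu_n$ of $J_n$ converges almost surely to a non-random probability measure $\mu$. They related $\mu$ to the Lyapunov exponent by the Thouless formula, which in our normalization reads
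\[
\gamma(z):=\lim_{n\to\infty}\frac1n\E\log\|G_n(z)\|=\int\log|z-w|\,d\mu(w)-\frac12\E\log|a_1| ,
\]
and they showed that $\mu$ is log-H\"older continuous, hence has no atoms. This leaves open what kind of measure $\mu$ is. The question goes back to the first numerical studies of these matrices \cite{FZ,DJZ,HOZ}. For the random sign matrix of Feinberg and Zee, in particular, the computed spectra look fractal.

The question is also old in the Hermitian case, where $\mu$ is the density of states. For the Anderson model $\mu$ is H\"older continuous, and it is smooth if the site distribution is itself H\"older continuous \cite{ST,CKM,B1}. For Bernoulli potentials at large coupling it has a singular component \cite{CKM}, and is eventually purely singular \cite{MM}. Bourgain \cite{B2} obtained a smooth density away from the band edges for a class of small algebraic couplings. Han \cite{Han} recently proved Poisson statistics at every coupling, in a form that does not require a density. As far as we know, neither the location of the transition nor the dimension of $\mu$ in the singular regime has been determined. We determine both, for Hermitian and non-Hermitian matrices alike.

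Let $h\in(0,\infty]$ be the Shannon entropy of $\omega_1$. Thus $h=-\sum p_i\log p_i$ if the law is purely atomic with masses $p_i$, and $h=\infty$ otherwise. Call a line in $\C$ an \emph{axis} if $(z-b)^2/a$ is real for all $z$ on the line and all $(a,b)\in\Sigma$. There are at most two axes. A line is an axis exactly when a Euclidean motion of the $z$-plane taking it to $\R$ turns the model into one with real $a_j$ and $b_j$. Put $d(z)=1$ if $z$ lies on an axis and $d(z)=2$ otherwise, and write $B(z,r)$ for the closed ball. Our main result is the following.

\begin{Thm}\label{main}
Assume A1--A3.
\begin{itemize}
\item[(a)] For $\mu$-almost every $z$,
\[
\lim_{r\to0}\frac{\log\mu(B(z,r))}{\log r}=\min\Big\{d(z),\frac{h}{\gamma(z)}\Big\}.
\]
\item[(b)] Off the axes, the restriction of $\mu$ to $\{2\gamma<h\}$ is absolutely continuous with respect to area, and its restriction to $\{2\gamma>h\}$ is singular.
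\item[(c)] On each axis, the restriction of $\mu$ to $\{\gamma<h\}$ is absolutely continuous with respect to length, and its restriction to $\{\gamma>h\}$ is singular.
\end{itemize}
\end{Thm}

\emph{Remarks.} 1. If $h=\infty$, for instance if the law has a non-atomic part however singular, then $\mu$ is the sum of a planar density and of linear densities on the axes.

2. The absolutely continuous part of a measure $\Delta u$ vanishes on each level set of $u$ \cite{APR}. As $2\pi\mu=\Delta\gamma$, the level set $\{2\gamma=h\}$ belongs to the singular side in (b), which therefore gives the full Lebesgue decomposition of $\mu$ in the plane. We do not decide the type of $\mu$ on the level set $\{\gamma=h\}$ of an axis.

3. In the Feinberg--Zee model $b_j=0$ and the $a_j$ are fair signs. The axes are $\R$ and $i\R$, and $h=\log2$. The polynomials $P_n=\det(z-J_n)$ satisfy $\E|P_n|^2=|z|^2\E|P_{n-1}|^2+\E|P_{n-2}|^2$, whence $2\gamma<\log2$ for $|z|^2<3/2$. In this disc $\mu$ therefore has no fractal component. Off the axes, $\mu$ has dimension less than two precisely where $\gamma>\frac12\log2$.

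4. For the Anderson--Bernoulli model, $a_j=1$ and $b_j=\pm v$ with equal probabilities, the density of states has local dimension $\min(1,\log2/\gamma)$ and changes type at $\gamma=\log2$. This holds for every real $v\ne0$.

\medskip

We deduce Theorem \ref{main} from a result on the continued fraction
\[
X(z)=\lim_{n\to\infty}G_n(0)=\cfrac{a_1}{z-b_1-\cfrac{a_2}{z-b_2-\cdots}}\ ,
\]
where matrices act as M\"obius maps. The law $\nu_z$ of $X(z)$ is the Furstenberg measure. Let $\alpha(z)$ be its entropy dimension (see Proposition \ref{frost}).

\begin{Thm}\label{furst}
Assume A1--A3. For $\mu$-almost every $z$,
\[
\alpha(z)=\min\Big\{d(z),\frac h{2\gamma(z)}\Big\}.
\]
\end{Thm}

For finitely supported laws satisfying a Diophantine condition, dimension formulas of this kind are due to Hochman and Solomyak \cite{HS} in the real case and to Rapaport and Ren \cite{RR} in the complex case. The condition holds for algebraic parameters, but these are $\mu$-null. We follow the scheme of \cite{H,HS,RR} with two changes. A projection estimate takes the place of Hochman's inverse theorem. The Diophantine condition is replaced by the fact that the formal Taylor series of $X$ at one point determines all the $\omega_j$, although $X$ need not be analytic there. For uniformly hyperbolic families analyticity plays this role \cite{H,SoT}. Our substitute is in the spirit of Gonchar's quasi-analytic classes defined by rational approximation.

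The passage to $\mu$ rests on the following picture. A site at distance $n$ from the centre of an eigenfunction moves the eigenvalue by about $e^{-2\gamma n}$, and there are about $e^{2hn}$ typical configurations within this distance. This suggests the upper bound $h/\gamma$, and counting of this kind underlies \cite{CKM,MM}. For the converse we show that, at small scales, $\mu$ is a mixture of convolutions of two distorted copies of Furstenberg measures, one from each side of the eigenfunction. The relative dilation and rotation of the two copies is spread out, so Marstrand's projection theorem applies. The use of that theorem scale by scale follows \cite{HSh}. The idea of combining it with quantitative equidistribution to bound Littlewood--Paley pieces in $L^1$ appears in recent work of Algom, Rodriguez Hertz and Wang \cite{ARW} and of Jin and Sahlsten \cite{JS} on self-conformal and self-similar measures. In our setting the two measures depend on the eigenvalue itself, and the spectral theorem is not available.

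\section{Products of random matrices}\label{sec2}

Write $G^{pq}$ for the entries of a matrix $G$, and put $G_{i,j}=g_{i+1}\cdots g_j$ and $x_n=G_n(0)$. Since $g_j(\infty)=0$, we have $G_n(\infty)=x_{n-1}$. For any $G$ with $G^{21}\ne0$,
\begin{equation}\label{mob}
G(x)=G(\infty)+\frac{T(G)}{Y(G)-x},\qquad T(G)=\frac{\det G}{(G^{21})^2},\quad Y(G)=-\frac{G^{22}}{G^{21}} .
\end{equation}
We identify non-zero vectors with points of the Riemann sphere and use the chordal distance $\chi(u,v)=|u\wedge v|/\|u\|\|v\|$. A matrix with $|\det G|=1$ is $\|G\|^2$-Lipschitz for $\chi$, and so is its inverse. Positive constants $c,C$ may change from line to line.

Everything in this section, as well as Theorem \ref{furst}, also holds for the \emph{transposed sequence} $g_1^Tg_2^T\cdots g_n^T$, with the same $\gamma$ and the same proofs.

The first proposition collects standard facts. We need them uniformly in $z$, so a proof is included in Appendix \ref{appa}.

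\begin{Prop}\label{basic}
There is a finite set $Z$ such that $\gamma$ is continuous and positive on $\C\setminus Z$, and the following hold uniformly for $z$ in a compact subset of $\C\setminus Z$ and for unit vectors $u,v$.
\begin{itemize}
\item[(i)] For each $\eps>0$, $\PP(|\log\|G_nv\|-n\gamma|>\eps n)\le Ce^{-cn}$.
\item[(ii)] $\PP(\|G_nv\|<e^{-L}\|G_n\|)\le Ce^{-cL}$ for $L\ge0$, and $\PP(|u^TG_nv|<e^{-L}\|G_n\|)\le Ce^{-cL}$ for $0\le L\le n$.
\item[(iii)] $X(z)$ exists almost surely, is continuous in probability, and $\PP(\chi(G_nv,X)>e^{-\gamma n})\le Ce^{-cn}$. A given ball of radius $r$ contains $X$ with probability at most $Cr^c$. The same holds for $G_nv$ if $r\ge e^{-n}$.
\item[(iv)] If the compact set misses the axes, then the $\nu_z$-measure of the $r$-neighbourhood of a circle on the sphere tends to $0$ with $r$, uniformly in $z$ and in the circle.
\end{itemize}
\end{Prop}

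Say that the sequence is \emph{$(L,N)$-regular at $z$} if
\begin{gather*}
\|G_i\|\,\|G_{i,j}\|\le e^L\|G_j\|\quad\text{for }0\le i\le j\le N,\\
\|G_n\|\ge e^{\gamma n/2}\quad\text{and}\quad\min_{p,q}|G_n^{pq}|\ge e^{-L}\|G_n\|\quad\text{for }L\le n\le N .
\end{gather*}
By (i) and (ii), applied to both sequences, this fails with probability at most $CN^2e^{-cL}$.

\begin{Lemma}\label{reg}
Let $L$ be large, $N\le e^{L/2}$, and let the sequence be $(L,N)$-regular at $z$. Then on the disc $B(z,e^{-5L})$ the entries of $G_n$, $L\le n\le N$, do not vanish, $|x_n|\le4e^L$, and
\begin{equation}\label{tail}
|x_{n'}-x_{n-1}|\le e^{5L}\|G_n(z)\|^{-2}\le e^{5L-\gamma(z) n},\qquad L\le n\le n'\le N .
\end{equation}
\end{Lemma}

\pf Each $g_j(\zeta)$ is affine in $\zeta$. Expand $G_n(\zeta)$ around $z$ and bound each undisturbed stretch by $\|G_{i,j}\|\le e^L\|G_j\|/\|G_i\|$. The norms telescope, and
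\[
\|G_n(\zeta)-G_n(z)\|\le\big((1+Ce^L|\zeta-z|)^n-1\big)\|G_n(z)\|\le e^{-3L}\|G_n(z)\| .
\]
So the moduli of the entries change by a factor of at most $2$. For $j\ge n$ this gives $|x_j-x_{j-1}|=|G_j^{21}G_j^{22}|^{-1}\le4e^{4L}\|G_n(z)\|^{-2}$. Sum over $j$. \epf

By a \emph{window} we mean one of two things. Either $\cK$ is a closed disc that misses $Z$ and the axes, and then $\K=\C$, $d=2$. Or the coefficients are real and $\cK\subset\R\setminus Z$ is a compact interval, and then $\K=\R$, $d=1$. Since $\mu(Z)=0$ and any axis can be moved to $\R$, it suffices to prove the theorems inside windows. In the rest of this section $z$ lies in a fixed window.

The next proposition says that the multiplier $T(G_n)$ is spread out down to very small scales. The cross-ratio in its proof is a form of Dolgopyat's non-integrability argument \cite{Do}; see \cite{Li} for much stronger estimates in the real case.

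\begin{Prop}\label{equi}
Let $\delta_n=\exp(-n^{1/4})$, and let $\mathcal G_n$ be generated by the $\omega_j$ with $j\notin(n/3,2n/3]$. Then
\[
\E\sup_{t\in\K\setminus\{0\}}\PP\big(|T(G_n)/t-1|\le\delta_n\mid\mathcal G_n\big)\le C\delta_n^d .
\]
\end{Prop}

\pf Consider the characters $e_\xi(t)=\exp(i\re(\bar\xi\log t))$, where $\xi\in\R$ if $\K=\R$ and $\xi\in\R+i\mathbb Z$ if $\K=\C$. Put $e_\xi(\infty)=1$. By Esseen's concentration inequality the supremum is at most
\[
C\delta_n^d\int_{|\xi|\le1/\delta_n}\big|\E\big(e_\xi(T(G_n))\mid\mathcal G_n\big)\big|\,d\xi ,
\]
where $d\xi$ is Haar measure. With $l=\lfloor n^{1/3}\rfloor$, it is enough to show that the integrand has mean at most $Ce^{-cl}$ when $1\le|\xi|\le1/\delta_n$.

Split the product into blocks, $G_n=B_0W_1B_1\cdots W_JB_J$, where $B_0$ and $B_J$ contain the first and the last third, the other blocks have length $l$, and $J\ge cl^2$. For any $2\times2$ matrices,
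\[
B^{21}(UBV)^{21}=(UB)^{21}(BV)^{21}-\det B\cdot U^{21}V^{21}.
\]
Take $B=B_i$, $V=W_{i+1}B_{i+1}$, and for $U$ everything to the left of $B_i$. Proposition \ref{basic}(i),(ii), with $L$ a small multiple of $l$, shows that outside probability $Ce^{-cl}$ the last term is at most $e^{4L}\|B\|^{-2}\le e^{-cl}$ times the preceding one. By induction, outside probability $Ce^{-cl}$,
\[
T(G_n)=(1+O(e^{-cl}))\prod_{i=1}^JT(B_{i-1}W_iB_i)\Big/\prod_{i=1}^{J-1}T(B_i).
\]
Given the $B_i$, the factors are independent. So it suffices to prove, for a block $W$ of length $l$ and all non-zero $u,v\in\K^2$, that
\begin{equation}\label{gap}
\big|\E\,e_\xi\big(\det W/(u^TWv)^2\big)\big|\le1-c/l .
\end{equation}

Let $\Lambda$ be a large constant. With probability at least $1/2$, $\|G_j\|^2$ first exceeds $\Lambda|\xi|$ before time $l/4$. Hence, for some $j\le l/4$, a block $M$ of length $j$ satisfies $\Lambda|\xi|\le\|M\|^2\le C\Lambda|\xi|$ with probability at least $1/l$. Write $W=UMV$ with $U,V$ of length at least $l/3$. Let $p,q$ be the unit vectors along $U^Tu$ and $Vv$, and let $p',q'$ come from independent copies $U',V'$. The alternating product of the four values of the character in (\ref{gap}) is $e_\xi(\kappa^{-2})$, where
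\[
\kappa=\frac{(p^TMq)(p'^TMq')}{(p^TMq')(p'^TMq)}=1+\frac{\det M\,(p\wedge p')(q\wedge q')}{(p^TMq')(p'^TMq)} .
\]
Fix $M$ as above. By Proposition \ref{basic}(iii), with probability at least $3/4$ the numbers $|p\wedge p'|$, $|q\wedge q'|$ and the four numbers $|p^TMq|/\|M\|,\dots$ all exceed a constant $c_1$ that does not depend on $\Lambda$. Then $c/\Lambda\le|\xi||\kappa-1|\le C/\Lambda$.

If $\K=\C$, fix also $p,p',q'$ satisfying these bounds. As a function of $q$, the quantity $\|M\|^2(\kappa-1)$ is then a M\"obius map from a compact family. The inequality $|\re(\bar\xi(\kappa-1))|\le c_2|\xi|\|M\|^{-2}$ therefore puts $q$ within $Cc_2$ of a circle. By Proposition \ref{basic}(iii),(iv) this has probability at most $1/4$ if $c_2$ is small.

In both cases, $c/\Lambda\le|\re(\bar\xi(\kappa-1))|\le C/\Lambda$ and $|\xi||\kappa-1|^2\le C/\Lambda^2$ with probability at least $1/2$. Fixing $\Lambda$ large and averaging over $M$, we get $\E|e_\xi(\kappa^{-2})-1|^2\ge c/l$. On the other hand, if the left side of (\ref{gap}) equals $1-\sigma$, then the character is within $\sqrt{2\sigma}$ of a unimodular constant in $L^2$. Hence $\E|e_\xi(\kappa^{-2})-1|^2\le32\sigma$, and (\ref{gap}) follows. \epf

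We use nested dyadic-type partitions $\cD_k$, for real $k\ge0$, of $\K$, of the projective line over $\K$, and of compact subsets of $PGL_2(\K)$. Their cells have diameter at most $e^{-k}$, and a ball of radius $Re^{-k}$ meets at most $C(1+R)^{\dim}$ of them. The cell containing $x$ is $\cD_k(x)$, and $H$ denotes Shannon entropy. Put $H_k=H(\cD_k(X))$.

\begin{Prop}\label{frost}
The limit $\alpha(z)=\lim H_k/k$ exists and is positive. If $0<s<\alpha(z_1)$, then uniformly for $z\in\K$ near $z_1$,
\begin{equation}\label{F}
\nu_z\{x:\ \nu_z(B(x,r))>r^s\}\le Cr^c,\qquad 0<r\le1 .
\end{equation}
\end{Prop}

\pf Let $\tau(k)$ be the first $n$ with $\|G_n\|^2\ge e^k$, let $\cF_k$ be the stopped $\sigma$-field, and let $p_k$ be the top left singular direction of $G_{\tau(k)}$. We have $X=G_{\tau(k)}(X')$, where $X'$ has law $\nu_z$ and is independent of $\cF_k$. By (\ref{sing}) and Proposition \ref{basic}(iii),
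\begin{equation}\label{pk}
\PP\big(\chi(X,p_k)>e^{t-k}\mid\cF_k\big)\le Ce^{-ct}.
\end{equation}
So $\cD_k(p_k)$ and $\cD_k(X)$ determine each other up to entropy $O(1)$, also conditionally on $\cF_{k'}$ for $k'\le k$.

Fix $m\ge1$ and put $D_i=\cD_{im}(p_{im})$. Since $G_{\tau(k)}^{-1}$ is $Ce^k$-Lipschitz, the conditional law of $D_{i+1}$ given $\cF_{im}$ has entropy at least $H_m-C$. By concavity the same is true given $D_1,\dots,D_i$. By (\ref{pk}) the jump $\xi_i=\log^+(e^{im}\chi(p_{im},p_{(i+1)m}))$ has an exponential tail given $\cF_{im}$, uniformly in $m$. It follows that the non-negative variable $-\log\PP(D_{i+1}\mid D_1,\dots,D_i)$ has conditional mean at least $H_m-C$ and conditional second moment at most $Cm^2$.

By the exponential Chebyshev inequality, the following hold outside an event of probability exponentially small in $n$:
\begin{itemize}
\item the realized path $(D_1,\dots,D_n)$ has probability at most $e^{-(n-1)(H_m-C)}$;
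\item $\sum_{i<n}\xi_i\le Cn$ and $\chi(X,p_{nm})\le e^{n-nm}$.
\end{itemize}
Given $D_{i+1}$ and $\lceil\xi_i\rceil$, there are at most $Ce^{d\lceil\xi_i\rceil}$ choices for $D_i$. So at most $e^{Cn}$ such paths are compatible with $X$ lying in a given ball of radius $e^{-nm}$. All these constants $C$ are independent of $m$.

Thus, if $s<s'<(H_m-C)/m$, then for each $r$ we can remove mass $O(r^c)$ from $\nu_z$ so that every ball of radius $2r$ has mass $O(r^{s'})$. The set in (\ref{F}) is covered by $r^{-s}$ such balls, and (\ref{F}) follows. Now (\ref{F}) implies $\liminf H_k/k\ge s$. Hence $\liminf H_k/k\ge\sup_m(H_m-C)/m$, and the limit exists. It is positive by Proposition \ref{basic}(iii). Finally, for fixed $m$, continuity in probability gives $H_m(z)\ge H_m(z_1)-C$ for $z$ near $z_1$. \epf

We can now describe $X$ at small scales. For large $k$ and small fixed $\eps>0$ put
\begin{equation}\label{scales}
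m=k^{1/20},\qquad\rho=e^{-k},\qquad\delta=e^{-m},\qquad Q=e^{\eps m},\qquad\cA=\{t\in\K:\ Q^{-1}\le|t|\le Q\}.
\end{equation}
An event is \emph{likely} if it fails with probability at most $Ce^{-cm}$, where $c$ and $C$ may depend on $\eps$. In the expressions $Q^C$ and $C\eps m$ the constant does not depend on $\eps$. Fix an even Schwartz function $\phi$ on $\K$ with $\hat\phi=1$ on $B(0,1)$ and $\hat\phi=0$ outside $B(0,2)$. Put $\phi_r=r^{-d}\phi(\cdot/r)$ and $\psi_r=\phi_{r/e}-\phi_r$. We write $t\eta$ for the image of a measure $\eta$ under multiplication by $t$.

\begin{Prop}\label{zoom}
Suppose that (\ref{F}) holds at $z$, with $0<s<d$. Let $\cE$ be a $\sigma$-field that contains $\omega_j$ for $1\le j\le\sqrt k$ and is independent of $(\omega_j)_{j>\sqrt k}$. Let $A\in\K$, with $|\log|A||\le\sqrt k$, and a probability measure $\theta$ on $B(0,Q^3)\subset\K$ be $\cE$-measurable. Let $\tau$ be the first $n$ with $\|G_n\|^2\ge|A|/\rho$.

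Then there are $t\in\cA$ and a probability measure $\eta$ on $B(0,Q)$ with $\eta(B(x,r))\le Q^8r^s$ for all $x,r$, both determined by $A,\omega_1,\dots,\omega_\tau$, and a random variable $U$ with conditional law $\eta$ given $\cE,\omega_1,\dots,\omega_\tau$, such that the following are likely. Here $\Pi=\theta*t\eta$.
\begin{itemize}
\item[(a)] $ck\le\tau\le Ck$ and $A(X-x_{\tau-1})=\rho\,tU+O(\rho e^{-ck})$.
\item[(b)] $H(\Pi;\cD_m)\ge sm+(1-s/d)H(\theta;\cD_m)-C\eps m$.
\item[(c)] If $\theta(B(x,r))\le Q^{10}r^s$ for all $x,r$, then $\|\Pi*\psi_\delta\|_1\le Q^C\delta^{s-d/2}$. If moreover $2s<d$, then $\int\Pi(B(x,\delta))\,d\Pi(x)\le Q^C\delta^{2s}$.
\end{itemize}
\end{Prop}

\pf The bound $\tau\ge ck$ is deterministic, and $\tau\le Ck$ is likely. Put $Y_n=Y(G_{\lceil2n/3\rceil,n})$, which is $\mathcal G_n$-measurable. The number $Y(G)$ depends only on the direction of $G^Te_2$. So by Proposition \ref{basic} it is likely that, for all $n\in[ck,Ck]$,
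\[
|G_n^{21}|\ge Q^{-1/3}\|G_n\|,\qquad|Y(G_n)-Y_n|\le e^{-ck}.
\]
Put $t_n=AT(G_n)/\rho$. It is then likely that $t_\tau\in\cA$ and $|Y_\tau|\le Q$. If these two conditions hold, set $t=t_\tau$ and $y=Y_\tau$. Otherwise set $t=1$ and $y=0$.

Summing (\ref{F}) over dyadic $r\le1/Q$, we see that the set $\Omega$ of those $x$ with $\nu_z(B(x,r))\le Q^3r^s$ for all $r$ has measure at least $1-CQ^{-c}$. Write $X=G_\tau(X')$. Let $\eta=\eta_y$ be the law of $1/(y-X')$ conditioned on the likely event $\{X'\in\Omega,\ |y-X'|\ge1/Q\}$. The map $u\mapsto y-1/u$ is $CQ^2$-Lipschitz for $\chi$, which gives the bound on $\eta(B(x,r))$. Put $U=1/(y-X')$ on that event, and let $U$ be a fresh sample of $\eta$ otherwise. Then (a) follows from (\ref{mob}).

Appendix \ref{appb} provides, for each of the three inequalities in (b) and (c), a function $\Xi_{\theta,\eta}\ge0$ on $\cA$ with $\int_\cA\Xi\,dt\le1$ and $\Lip\Xi\le\delta^{-C}$, such that the inequality holds whenever $\Xi(t)\le Q^3$. Fix $n\in[ck,Ck]$ and condition on $\cE$ and $\mathcal G_n$. This fixes $A$, $\theta$ and $\eta_{Y_n}$. As $\delta_n$ is smaller than any power of $\delta$, the set $\{\Xi>Q^3\}$ is covered by $CQ^{d-3}\delta_n^{-d}$ sets of the form $\{t':|t'/t''-1|\le\delta_n\}$. By Proposition \ref{equi}, $t_n$ falls in this set with probability at most $C/Q$. Sum over $n$. \epf

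\section{Local description of the eigenvalues}\label{sec3}

In this section $\cK$ is any compact subset of $\K\setminus Z$, where $\K=\C$, or $\K=\R$ and the coefficients are real. We write $J_I$ for the Jacobi matrix on an integer interval $I$. Lemma \ref{reg} with $r=e^{-5L}$ gives, for $z$ in a neighbourhood of $\cK$,
\begin{equation}\label{wegner}
\PP\big(\dist(z,\spec J_n)\le r\big)\le Cn^2r^c,\qquad r\ge e^{-n}.
\end{equation}
(If $n>e^{L/2}$ the bound is trivial.) We shall also use a consequence of Bernstein's inequality:
\begin{equation}\label{bern}
\parbox{0.82\textwidth}{on any disc, a polynomial of degree at most $n$ has at least half its maximal modulus on a subset of relative area at least $c/n^2$.}
\end{equation}

In addition to (\ref{scales}) we use the scales
\[
N=\lceil e^m\rceil,\quad L=k^{1/10},\quad\ell=\lceil k^{1/5}\rceil,\quad n_0=\lceil k^{1/3}\rceil,\quad M=\lceil k^2\rceil,\quad\beta=e^{-c_0\ell},
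\]
where $c_0$ is a small constant. An event is \emph{negligible} if it has probability at most $Ce^{-cL}$. A union of $N^C$ negligible events is negligible.

Let $S_j=\spec J_{(j,j+\ell]}$. For each point of $S_0$ within $2\beta$ of $\cK$ choose a nearest point $z_0\in\cK$ and call it an \emph{anchor}. The anchors depend only on $\omega_1,\dots,\omega_\ell$, so they are independent of
\[
G_n^+=g_{\ell+1}\cdots g_{\ell+n}\qquad\text{and}\qquad G_n^-=g_0^Tg_{-1}^T\cdots g_{1-n}^T .
\]
Outside a negligible event, both sequences are $(L,2N)$-regular at every anchor. Put $x_n^\pm=G_n^\pm(0)$ and
\[
\Phi(\zeta,x,y)=(y,1)\,G_\ell(\zeta)\,(x,1)^T,\qquad F_{n,n'}(\zeta)=\Phi\big(\zeta,x^+_n(\zeta),x^-_{n'}(\zeta)\big).
\]
The characteristic polynomial of $J_{(-n',\ell+n]}$ is a constant times $(G_n^+)^{22}(G^-_{n'})^{22}F_{n,n'}$. For $n,n'\in[n_0,2N]$, Lemma \ref{reg} shows that its zeros in $B(z_0,e^{-5L})$ are those of $F_{n,n'}$. It also shows that $F_{n,n'}$ and its first two derivatives are at most $e^{C\ell}$ on $B(z_0,8\beta)$. At a zero of $\Phi$ one has $\Phi_x\Phi_y=-\det G_\ell$. Hence at a zero of $F_{n,n'}$ in this disc,
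\begin{equation}\label{phix}
e^{-C\ell}\le|\Phi_x|,\,|\Phi_y|\le e^{C\ell}.
\end{equation}

\begin{Lemma}\label{simple}
Outside a negligible event, the following hold for all anchors $z_0$ and all $n,n',p,p'\in[n_0,2N]$.
\begin{itemize}
\item[(a)] $|F'_{n,n'}|\ge e^{-C\ell}$ at every zero of $F_{n,n'}$ in $B(z_0,7\beta)$.
\item[(b)] If $\lambda\in B(z_0,6\beta)$ is a zero of $F_{n,n'}$, then $F_{p,p'}$ has exactly one zero $\lambda'$ within $e^{-C_1\ell}$ of $\lambda$, and
\[
|\lambda-\lambda'|\le e^{C\ell}\big(\|G^+_{\min(n,p)}(z_0)\|^{-2}+\|G^-_{\min(n',p')}(z_0)\|^{-2}\big)\le e^{-cn_0}.
\]
If the coefficients are real, then $\lambda'$ is real if and only if $\lambda$ is.
\end{itemize}
\end{Lemma}

We say that $\lambda$ and $\lambda'$ in (b) are \emph{matched}.

\medskip
\pf (a) Let $\Psi(\zeta)$ be the solution $x$ of $\Phi(\zeta,x,x^-_{n'}(\zeta))=0$. It is a rational function of degree $O(N)$, independent of $G^+$. At a zero $\lambda$ we have $x_n^+(\lambda)=\Psi(\lambda)$ and $F'_{n,n'}=\Phi_x\cdot((x_n^+)'-\Psi')$. By Cauchy's estimate, $|(x_n^+)'|\le e^{7L}$ on $B(z_0,7\beta)$. In view of (\ref{phix}) it suffices to rule out $|\Psi'(\lambda)|\le2e^{7L}$.

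Let $V$ consist of the critical values of $\Psi$ together with $\Psi(\infty)$ and $\Psi(z_0)$. If $|\Psi'(\lambda)|\le2e^{7L}$, then the disc $B(\Psi(\lambda),60e^{7L}\beta)$ meets $V$. Otherwise $\Psi$ would have a univalent holomorphic inverse branch on this disc, and by Koebe's $1/4$ theorem its image would contain $z_0$, which is absurd. So $x_n^+(z_0)$ lies within $Ce^{7L}\beta$ of $V$. This set has $O(N)$ points and is independent of $G^+$. By Proposition \ref{basic}(iii) the event is negligible.

(b) Bound $F_{n,n'}-F_{p,p'}$ by (\ref{tail}), and apply Rouch\'e's theorem using (a) and the bound on $F''_{n,n'}$. The last assertion follows from uniqueness and conjugation symmetry. \epf

We attach eigenvalues to positions by means of the weights
\[
u_j(\zeta)=\min\big\{1,(2-\dist(\zeta,S_j)/\beta)_+\big\},\qquad w_j=u_j\prod_{j-\ell<i<j}(1-u_i).
\]
The function $w_0$ is $\ell/\beta$-Lipschitz and depends only on the $\omega_j$ with $|j|\le\ell$. Every point of $\cK$ where $w_0\ne0$ lies within $4\beta$ of an anchor. A \emph{test function} is a Lipschitz function $f$ on $\K$ with $|f|\le1$ and support in $\cK$. If $\K=\R$ it is extended by zero to $\C\setminus\R$, and $\Lip f$ refers to $\R$. Define
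\[
\sigma_k(f)=\E\sum_{\lambda\in\spec J_{(-M,\ell+M]}}w_0(\lambda)f(\lambda).
\]

\begin{Lemma}\label{local}
For every test function,
\begin{equation}\label{approx}
\Big|\int f\,d\mu-\sigma_k(f)\Big|\le Ce^{-m/2}+Ce^{-cM}\Lip f .
\end{equation}
Moreover $\mu(B(z,r))\le Cr^c$, uniformly for $z$ in compact subsets of $\C\setminus Z$.
\end{Lemma}

\pf Let $N\le n\le2N$. We first show that, outside a negligible event, every eigenvalue $\lambda\in\cK$ of $J_n$ lies within $\beta$ of some $S_j$ with $0\le j\le n-\ell$.

Conjugate $J_n$ to the symmetric matrix with off-diagonal entries $\sqrt{a_j}$, and let the eigenvector have its largest modulus at $i$. Choose $I=(j,j+\ell]\subset(0,n]$ containing $i$, with $i$ at distance at least $\ell/3$ from each end of $I$ that is not an end of $(0,n]$. Suppose that $\dist(\lambda,S_j)>\beta$. The eigenvalue equation on $I$ shows that the resolvent entry from $i$ to one of these ends has modulus at least $c$ at $\lambda$. By Cramer's rule this entry is comparable to
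\[
|G_{j,i-1}^{22}|/|G_{j,j+\ell}^{22}|\qquad\text{or}\qquad|G_{i,j+\ell}^{22}|/|G_{j,j+\ell}^{22}| ,
\]
where the product in the numerator has length at most $2\ell/3$. On $B(\lambda,\beta/2\ell)$ the denominator changes by a factor of at most $2$. By (\ref{bern}) the ratio exceeds a positive constant on a set of area $c\beta^2/\ell^4$. But at each fixed point near $\cK$ this has probability at most $Ce^{-c\ell}$, by Proposition \ref{basic}. If $c_0$ is small, Fubini's theorem and Markov's inequality show that the event is negligible.

Next, by independence and (\ref{wegner}), outside a negligible event no point of $\cK$ is within $2\beta$ of both $S_i$ and $S_j$, where $-2\ell\le i,j\le n$ and $|i-j|\ge\ell$. The two facts together give $\sum_{j=-\ell}^nw_j(\lambda)=1$ at every eigenvalue $\lambda\in\cK$ of $J_n$. Insert this into $\E\sum_\lambda f(\lambda)$.

For $M\le j\le n-\ell-M$, stationarity and Lemma \ref{simple}(b) show that the $j$th term equals $\sigma_k(f)+O(e^{-cL}+e^{-cM}\Lip f)$. For $j<M$, let $z_0$ be an anchor defined from $S_j$. It is independent of $x=G_{M+\ell,n}(0)$. Outside a negligible event, the eigenvalues in $B(z_0,e^{-5L})$ are the zeros of $G_{M+\ell}^{21}x+G_{M+\ell}^{22}$, this function is holomorphic and at most $e^{CM}$ there, and it is at least $e^{-CM}$ at $z_0$. Here we use Lemma \ref{reg} and Proposition \ref{basic}(iii). By Jensen's formula it has at most $CM$ zeros in $B(z_0,4\beta)$. The right end is treated in the same way, so the boundary terms total $O(M^3)$. Therefore
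\begin{equation}\label{finite}
\Big|\E\int f\,d\mu_n-\sigma_k(f)\Big|\le CM^3/N+Ce^{-cM}\Lip f,\qquad N\le n\le2N .
\end{equation}

The ranges of $n$ for $k$ and $k+1$ overlap. Summing (\ref{finite}) over $k,k+1,\dots$, we find that $\sigma_k(f)$ converges at the rate stated in (\ref{approx}). If $\K=\C$, the limit is $\int f\,d\mu$ because $\mu_n\to\mu$.

If $\K=\R$, apply the complex case to $f_k(\zeta)=f(\re\zeta)(1-e^k|\im\zeta|)_+$. By Lemma \ref{simple}(b), outside a negligible event a non-real eigenvalue contributing to $\sigma_k(f_k)$ would be at least $e^{-C_1\ell}$ from its conjugate, so there is none. Hence $\sigma_k(f_k)-\sigma_k(f)\to0$. Since $\int f_k\,d\mu\to\int f\,d\mu$, the limit is again $\int f\,d\mu$.

For the last assertion take $\K=\C$, let $f$ be a bump function at scale $r$, and choose $k$ so that $N$ is a small power of $1/r$. Then combine (\ref{approx}), (\ref{finite}) and (\ref{wegner}). \epf

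The last lemma expresses an eigenvalue as a sum of contributions from the two sides. Let $\lambda_0\in\K\cap B(z_0,5\beta)$ be a zero of $F_0=F_{n_0,n_0}$, and put
\[
A_+=-\Phi_x/F_0'(\lambda_0),\qquad A_-=-\Phi_y/F_0'(\lambda_0),
\]
with the partial derivatives taken at this zero. These numbers lie in $\K$ and depend only on the $\omega_j$ with $-n_0<j\le\ell+n_0$. Outside a negligible event $|\log|A_\pm||\le C\ell$. When this bound fails we redefine $A_\pm=1$.

\begin{Lemma}\label{linear}
Outside a negligible event the following holds. Let $n_\pm\in(n_0,M]$ satisfy $\|G^\pm_{n_\pm}(z_0)\|^2\ge|A_\pm|/\rho$. Let $\lambda_*$ and $\lambda$ be the zeros of $F_*=F_{n_+-1,n_--1}$ and of $F_{M,M}$ matched with $\lambda_0$. Then
\[
\lambda=\lambda_*+\sum_\pm A_\pm\big(x^\pm_M(z_0)-x^\pm_{n_\pm-1}(z_0)\big)+O(\rho e^{-c\ell}).
\]
\end{Lemma}

\pf Put $\Delta_\pm=x_M^\pm-x^\pm_{n_\pm-1}$. By (\ref{tail}), $|A_\pm\Delta_\pm|\le e^{5L}\rho$ on $B(z_0,e^{-5L})$. By Lemma \ref{simple}(b), $|\lambda-\lambda_*|\le e^{C\ell}\rho$. Hence
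\[
0=F_{M,M}(\lambda)=F_*'(\lambda_*)(\lambda-\lambda_*)+\Phi_x\Delta_+(\lambda)+\Phi_y\Delta_-(\lambda)+O(e^{C\ell}\rho^2).
\]
The three coefficients differ by $O(e^{-cn_0})$ from those in the definition of $A_\pm$. So $\lambda-\lambda_*=\sum A_\pm\Delta_\pm(\lambda)+O(\rho e^{-cn_0})$. By Cauchy's estimate, $A_\pm(\Delta_\pm(\lambda)-\Delta_\pm(z_0))=O(\beta e^{10L}\rho)$. \epf

\section{Proofs of Theorems \ref{main} and \ref{furst}}\label{sec4}

Theorem \ref{furst} needs two lemmas. The first replaces the Diophantine condition.

\begin{Lemma}\label{jets}
Let $z\notin Z$. There is a set $\Omega_z$ of sequences $(\omega_j)_{j\ge1}$, of probability one, on which the $p$th Taylor coefficient of $x_n$ at $z$ converges as $n\to\infty$ to a limit $X^{(p)}$, for every $p\ge0$. Distinct sequences in $\Omega_z$ have distinct $(X^{(p)})_{p\ge0}$.
\end{Lemma}

\pf Let $\Omega_z$ be the set where the following two properties hold for all large $n$.
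\begin{itemize}
\item[(1)] On $B(z,n^{-A})$ the function $x_n$ is holomorphic, $|x_n|\le n^A$ and $|x_n-x_{n-1}|\le n^Ae^{-\gamma(z)n}$. Also $|G_n^{22}(z)|\ge1$.
\item[(2)] For $\zeta$ in a compact subset of $\C\setminus Z$, outside a set of area $e^{-cn}$, the limit $X(\zeta)$ exists, $\chi(x_n,X)\le e^{-\gamma(\zeta)n}$ and $|\log\|G_ne_2\|-n\gamma(\zeta)|\le\eps n$. This is required for every compact set and every $\eps>0$, and $c$ and the threshold for $n$ depend on both.
\end{itemize}
Both hold almost surely by the Borel--Cantelli lemma. For (1) use Lemma \ref{reg} with $L$ a large multiple of $\log n$, which fixes the constant $A$. For (2) use Proposition \ref{basic} and Fubini's theorem. By (1) the Taylor coefficients converge.

Suppose that $\omega,\tilde\omega\in\Omega_z$ have the same limits. Say that a disc has \emph{depth} $D$ if $\chi(X,\tilde X)\le e^{-D}$ on at least half of its area. By (1), the coefficients of $x_n-\tilde x_n$ of order at most $\sqrt n$ are $O(e^{-cn})$. So $|x_n-\tilde x_n|\le e^{-\sqrt n/2}$ on $B(z,n^{-A}/e)$. By (2), $B(z,r)$ has depth $r^{-c_1}$ for all small $r$, where $c_1=1/(3A)$.

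\emph{Claim.} Given $\Lambda\ge3$ and a compact subset of $\C\setminus Z$, there are $r_0<1$ and $C_2$ with this property. If $z'$ is in the compact set, $r\le r_0$, and $B(z',r)$ has depth $D\ge C_2\log(1/r)$, then $\chi(X,\tilde X)\le e^{-D/(40\log\Lambda)}$ on $B(z',\Lambda r)$ outside a set of area $e^{-cD}\le r^2/10$.

To prove it, put $\gamma=\gamma(z')$ and $n=\lceil D/\gamma\rceil$. Take $\eps$ much smaller than $\gamma/\log\Lambda$, and $r_0$ so small that $|\gamma(\zeta)-\gamma|\le\eps$ on $B(z',3\Lambda r_0)$. The polynomial $R=G_ne_2\wedge\tilde G_ne_2$ satisfies
\begin{equation}\label{wedge}
|R|=\|G_ne_2\|\,\|\tilde G_ne_2\|\,\chi(x_n,\tilde x_n).
\end{equation}
By (2) and (\ref{bern}), the subharmonic function $v=\log|R|-(2\gamma+5\eps)n$ is non-positive on $B(z',3\Lambda r_0)$. On a third of $B(z',r)$ it is at most $2-D$. Averaging over discs of radius $2r$ gives $v\le-D/13$ on all of $B(z',r)$. The three circles theorem, with radii $r,\Lambda r,e\Lambda r$, then gives $v\le-D/(26\log\Lambda)$ on $B(z',\Lambda r)$. Outside the exceptional sets in (2), $\chi(x_n,\tilde x_n)\le e^{v+9\eps n}$ by (\ref{wedge}). The claim follows.

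Choose $\Lambda$ with $40\log\Lambda\le\Lambda^{c_1/2}$. Start from $r=r_0\Lambda^{-i}$ and apply the claim $i$ times. The depth stays above $r^{-c_1/2}$ throughout, so the claim is applicable when $i$ is large. Letting $i\to\infty$, we find that $X=\tilde X$ on half of $B(z,r_0)$.

The claim with $D\to\infty$ shows that equality on half of a small disc centred at $z'$ implies equality almost everywhere on $B(z',r_0)$. Since $\C\setminus Z$ is connected, $X=\tilde X$ almost everywhere in $\C$. For large $|\zeta|$ the continued fractions converge uniformly, and their expansions at infinity determine $\omega_1,\omega_2,\dots$ in turn. Hence $\omega=\tilde\omega$. \epf

\begin{Lemma}\label{growth}
Let $z$ lie in a window and put $\alpha=\alpha(z)$. Let $u$ be a random element of a fixed compact subset of $PGL_2(\K)$, independent of the $\omega_j$. Then, uniformly in the law of $u$,
\[
H(\cD_J(uX))\ge\alpha J+\tfrac13(1-\alpha/d)H(\cD_J(u))-o(J),\qquad J\to\infty .
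\]
\end{Lemma}

\pf Let $0<s<\alpha$. We show that for large $k$, in the notation (\ref{scales}),
\begin{equation}\label{step}
H\big(\cD_{k+m}(uX)\mid\cD_k(uX)\big)\ge sm+\tfrac13(1-s/d)H\big(\cD_{k+m}(u)\mid\cD_k(u)\big)-C\eps m .
\end{equation}
The lemma follows by summing along $k_{i+1}=k_i+k_i^{1/20}$ and letting $\eps\to0$, $s\to\alpha$.

Conditioning on $\cD_k(u)$ can only decrease the left side. Multiplying $u$ on the left by a bounded element changes both sides by $O(1)$. So we may assume that $u$ is within $C\rho$ of the identity. Normalize $u^{22}=1$. For $|x|\le2Q$,
\[
\Theta(x):=\frac{u(x)-x}\rho=\frac{u^{12}+(u^{11}-1)x-u^{21}x^2}\rho+O(\rho Q^3).
\]
Let $\theta_x$ be the law of $\Theta(x)$ for $|x|\le Q$, and the unit mass at $0$ otherwise. Put $\hat x=x_{\lfloor\sqrt k\rfloor}$ and apply Proposition \ref{zoom} with $A=1$, $\theta=\theta_{\hat x}$ and $\cE=\sigma(\omega_j:1\le j\le\sqrt k)$. It is likely that $|\hat x|\le Q$ and $|X-\hat x|\le e^{-c\sqrt k}$, and hence that
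\[
uX=x_{\tau-1}+\rho\big(tU+\Theta(\hat x)+O(\delta)\big).
\]
Given $\omega_1,\dots,\omega_\tau$, the variable $tU+\Theta(\hat x)$ has law $\Pi$. On the likely event, $\cD_k(uX)$ takes at most $Q^C$ values, and $\cD_{k+m}(uX)$ determines the $\cD_m$-cell of this variable up to $Q^C$ choices. The complementary event contributes $O(1)$ to the entropy, because $\Pi$ charges at most $\delta^{-C}$ cells. So the left side of (\ref{step}) is at least
\[
\E H(\Pi;\cD_m)-C\eps m\ge sm+(1-s/d)\,\E H(\theta_{\hat x};\cD_m)-C\eps m .
\]
Three independent copies of $\hat x$ are likely to be bounded by $Q$ and $1/Q$-separated. By Lagrange interpolation, the values of $\Theta$ at three such points, known to within $\delta$, determine $u$ to within $Q^C\rho\delta$. Hence $H(\cD_{k+m}(u))\le3\E H(\theta_{\hat x};\cD_m)+C\eps m$, and (\ref{step}) follows. \epf

\noindent\emph{Proof of Theorem \ref{furst}.} We work in a window. Clearly $\alpha\le d$. Fix $\eps>0$ and, for large $n$, put
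\[
k=2(\gamma+\eps)n,\qquad\tau=\tau(k),\qquad W=G_\tau,\qquad D=\cD_k(p_k),
\]
in the notation of the proof of Proposition \ref{frost}. By (\ref{pk}), $H(D)=\alpha k+o(n)$. With probability $1-o(1)$,
\begin{equation}\label{taurange}
n+\sqrt n\le\tau\le(1+2\eps/\gamma)n .
\end{equation}
Since $D$ is determined by $\omega_1,\dots,\omega_\tau$ and takes at most $e^{Cn}$ values, we get $\alpha\le h/2\gamma$ on letting $\eps\to0$. It remains to prove the lower bound.

\emph{Step 1: the choice of $z$.} Take a finite Borel partition of $\Sigma$ into $q$ sets of positive probability, with entropy $h'$. The supremum of such $h'$ is $h$. Realize $\omega_j$ as $\omega_j^{\iota_j}$, where $\omega_j^i$ has the law conditioned on the $i$th set, the index $\iota_j$ has entropy $h'$, and all these variables are independent. Call $(\omega_j^1,\dots,\omega_j^q)$ the \emph{menu} at $j$.

Given the menus, consider the non-zero polynomials $Ge_2\wedge\tilde Ge_2$, where $G$ and $\tilde G$ are products over the same subinterval of $(0,n]$ for two choices of the indices. Let $\mathcal R_n$ be the set of all their zeros. It has at most $e^{Cn}$ points. By the H\"older bound in Lemma \ref{local}, the Borel--Cantelli lemma and Fubini's theorem, there is $C_3$ such that for $\mu$-almost every $z$ in the window, almost surely
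\begin{equation}\label{away}
\dist(z,\mathcal R_n)\ge e^{-C_3n}\quad\text{for all large }n .
\end{equation}
Fix such a $z$. We show that $\alpha\ge\min(d,h'/2\gamma)$, which suffices.

\emph{Step 2: recovering the indices from $W$.} By the theorems of Lusin and Egorov there is a compact set $\Omega\subset\Omega_z$ of probability at least $1-\eps$ on which each $X^{(p)}$ is continuous, each Taylor coefficient converges uniformly, and $|G_i^{22}(z)|\ge1$ for all $i$ beyond a fixed threshold. Choose $\eps_1>0$ so that the entries of a menu are $\eps_1$-separated with probability at least $1-\eps$. By Lemma \ref{jets} and compactness there are $P$, $i_0$ and $c$ with the following property. If two sequences in $\Omega$ have $\eps_1$-separated first terms and $i\ge i_0$, then $x_i-\tilde x_i$ has a Taylor coefficient at $z$ of order at most $P$ and modulus at least $c$.

Call a site $j$ \emph{good} if $(\omega_j,\omega_{j+1},\dots)\in\Omega$ and the menu at $j$ is $\eps_1$-separated. Let $\mathcal S$ record $\tau$, the bad sites in $(0,n]$, and the indices at those sites. A site is bad with probability at most $2\eps$. So $H(\mathcal S)\le\eps'n$ for large $n$, where $\eps'\to0$ as $\eps\to0$.

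Consider two outcomes with the same menus and the same $\mathcal S$ that satisfy (\ref{taurange}), and (\ref{away}) from $n$ onwards. Suppose that their indices first differ at a site $j\le n$. This site is good for both. Let $G,\tilde G$ be the two products over $[j,\tau]$, and consider
\[
R=Ge_2\wedge\tilde Ge_2=G^{22}\tilde G^{22}\big(G(0)-\tilde G(0)\big).
\]
The Taylor coefficients of $1/(G^{22}\tilde G^{22})$ of order at most $P$ are at most $e^{Cn}$. So $R$ has a coefficient $R_p$, $p\le P$, with $|R_p|\ge e^{-Cn}$. By (\ref{away}), $|R_p|\le(e^{Cn}\deg R)^p|R(z)|$. Hence $|R(z)|\ge e^{-Cn}$, and therefore
\begin{equation}\label{sep}
\chi\big(W(0),\tilde W(0)\big)\ge e^{-Cn}.
\end{equation}

\emph{Step 3: entropy.} For each value of $D$ fix a possible value $W_D$ of $W$, and put $u=W_D^{-1}W$. Both matrices have squared norm comparable to $e^k$, and their top left singular directions are within $e^{-k}$ of each other. So $\|u\|\le C$. Let $J=C_4n$ with $C_4$ large. By (\ref{sep}), on an event of probability $1-o(1)$ the indices $\iota_1,\dots,\iota_n$ are determined by the menus, $\mathcal S$, $D$ and $\cD_J(u)$. The indices are independent of the menus, so
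\begin{equation}\label{excess}
H(\cD_J(u)\mid D)\ge\big(h'-2(\gamma+\eps)\alpha-\eps'\big)n-o(n).
\end{equation}

Write $X=W(X')$, where $X'$ has law $\nu_z$ and is independent of $W$. Since $uX'=W_D^{-1}X$ and $W_D^{-1}$ is $Ce^k$-Lipschitz, (\ref{pk}) gives
\[
H(\cD_J(uX')\mid D)\le H(\cD_{k+J}(X)\mid D)+C\le H_{k+J}-H_k+C=\alpha J+o(n).
\]
Applying Lemma \ref{growth} conditionally on $D$, we obtain $(1-\alpha/d)H(\cD_J(u)\mid D)=o(n)$. By (\ref{excess}), either $\alpha=d$ or $h'\le2(\gamma+\eps)\alpha+\eps'$. Let $\eps\to0$. \epf

\noindent\emph{Proof of Theorem \ref{main}.} Below, $\vartheta\ge0$ is a fixed test function for a window $\cK$. Recall that $\vartheta$ vanishes off $\K$, so that $\vartheta\mu$ is a measure on $\K$.

\emph{Step 1: $\mu$ as a mixture of convolutions.} Suppose that (\ref{F}) holds uniformly on $\cK$, for both the original and the transposed sequence, with some $s\in(0,d)$. Outside a negligible event, each eigenvalue contributing to $\sigma_k(f)$ is matched with an eigenvalue $\lambda_0\in\K$ of $J_{(-n_0,\ell+n_0]}$ lying within $5\beta$ of an anchor. Assign one such anchor to each $\lambda_0$. There are at most $\ell$ anchors and $3n_0$ values of $\lambda_0$, so we may take a union bound over all pairs.

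Condition on $\omega_1,\dots,\omega_\ell$, which fixes the anchor $z_0$. Apply Proposition \ref{zoom} at $z_0$ to $G^-$, with $A=A_-$ and with $\cE$ generated by the first $\sqrt k$ sites on both sides. This yields $\tau_-,t_-,\eta_-,U_-$. Then apply it to $G^+$, with $A=A_+$ and $\theta=t_-\eta_-$, adding the whole left side to $\cE$. Note that $\theta$ satisfies the hypothesis of part (c).

Use Lemma \ref{linear} with $n_\pm=\tau_\pm$, and replace $x_M^\pm(z_0)$ by its limit using Proposition \ref{basic}(iii). It is likely that
\[
\lambda=\lambda_*+\rho(t_+U_++t_-U_-)+O(\rho e^{-c\ell}).
\]
We may define $\lambda_*$ as the eigenvalue of $J_{(1-\tau_-,\ell+\tau_+-1]}$ in $\K$ nearest to $\lambda_0$, or as $\lambda_0$ if there is none. Then $\lambda_*$ is determined by the sites up to the two stopping times. Given these sites, $U_+$ and $U_-$ are independent with laws $\eta_+$ and $\eta_-$. Also $w_0(\lambda)=w_0(\lambda_0)+O(e^{-cn_0})$. By Lemma \ref{local}, every test function with $\Lip f\le C/(\rho\delta)$ satisfies
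\begin{equation}\label{mix}
\int f\,d\mu=\E\sum_{\lambda_0}w_0(\lambda_0)\int f(\lambda_*+\rho x)\,d\Pi(x)+O(e^{-cm}).
\end{equation}
Here $\Pi=t_-\eta_-*t_+\eta_+$ is supported in $B(0,2Q^2)$ and is likely to satisfy the bounds of Proposition \ref{zoom}(c).

\emph{Step 2: if $2s>d$, then $\vartheta\mu$ is absolutely continuous.} Put $r=\rho\delta$ and apply (\ref{mix}) to a constant multiple of $\vartheta\cdot(g*\psi_r)$, where $|g|\le1$. On the support of each term, $\vartheta$ is constant up to $O(\rho Q^2)$. Taking the supremum over $g$, we get for small $\eps$
\[
\|(\vartheta\mu)*\psi_r\|_1\le3n_0Q^C\delta^{s-d/2}+Ce^{-cm}\le C\exp\big(-c\log^{1/20}(1/r)\big).
\]
This holds for all small $r$. So the series $\vartheta\mu=(\vartheta\mu)*\phi+\sum_{i\ge0}(\vartheta\mu)*\psi_{e^{-i}}$ converges in $L^1(\K)$.

\emph{Step 3: if $2s<d$, then $\vartheta\mu$ has lower local dimension at least $2s$ almost everywhere.} Let $0<s'<2s$. Call a cell of $\cD_{k+m}$ \emph{heavy} if it carries more than the fraction $\delta^{s'}$ of the $\vartheta\mu$-mass of the cell of $\cD_k$ containing it. Each cell of $\cD_k$ contains at most $\delta^{-s'}$ heavy cells. Let $V$ be the union of the heavy cells, and apply (\ref{mix}) to $f=\vartheta\cdot(1-\dist(\cdot,V)/\rho\delta)_+$.

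In each term the integrand is supported on at most $Q^C\delta^{-s'}$ cells of $\cD_m$. By the Cauchy--Schwarz inequality and Proposition \ref{zoom}(c), the integral is likely to be at most $(Q^C\delta^{2s-s'})^{1/2}$. So $(\vartheta\mu)(V)\le Ce^{-cm}$ for small $\eps$. This is summable along $k_{i+1}=k_i+k_i^{1/20}$. Hence almost every $z$ lies in only finitely many heavy cells, and $(\vartheta\mu)(\cD_{k_i}(z))\le C(z)e^{-s'k_i}$. The assertion follows, because $k_{i+1}/k_i\to1$ and local dimensions computed with dyadic cells and with balls agree almost everywhere.

\emph{Step 4: if $h<\infty$, then in any window $\vartheta\mu$ has upper local dimension at most $h/\gamma_0$ almost everywhere, where $\gamma_0=\min_\cK\gamma$.} Put $n=\lceil k/(2\gamma_0-4\eps)\rceil$. By Lemma \ref{simple}(b) and Proposition \ref{basic}(i), outside a negligible event every eigenvalue contributing to $\sigma_k(\vartheta)$ lies within $\rho$ of $\spec J_{(-n,\ell+n]}$. Call a configuration on $(-n,\ell+n]$ \emph{typical} if it has probability at least $e^{-2n(h+2\eps)}$. Let $V_k$ be the union of the spectra of the typical configurations. Then $|V_k|\le3ne^{2n(h+2\eps)}$.

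Apply (\ref{approx}) to $f=\vartheta\cdot\min\{1,(\dist(\cdot,V_k)/\rho-1)_+\}$. Up to $O(e^{-cm})$, the mass that $\vartheta\mu$ puts at distance more than $2\rho$ from $V_k$ is at most
\[
\E[\mathcal W;\ \text{the configuration is not typical}],\qquad\mathcal W=\sum_{\lambda_0}w_0(\lambda_0)\vartheta(\lambda_0).
\]
The variable $\mathcal W$ depends only on the inner sites $(-n_0,\ell+n_0]$. It satisfies $\mathcal W\le3n_0$ and, by (\ref{approx}), $\E\mathcal W\le2$.

Let the \emph{information} of a site be minus the logarithm of the probability of its value. In a configuration that is not typical, either the inner sites have total information above $2\eps n$, or the remaining sites have total information above $2n(h+\eps)$. The first event has probability $O(n_0/k)$ by Markov's inequality. The second is independent of $\mathcal W$; let $q_k$ be its probability. The expectation is thus at most $Cn_0^2/k+2q_k$. This is summable along $k=(1+\eps)^i$. For $q_k$ this follows by truncation at level $n$ and Chebyshev's inequality, as in Etemadi's proof of the strong law.

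So almost every $z$ lies within $2\rho$ of $V_k$ for all large $k$ in this sequence. Among the points within $2\rho$ of $V_k$, those with $(\vartheta\mu)(B(z,4\rho))<e^{-2n(h+3\eps)}$ have total mass at most $3ne^{-2\eps n}$, which is also summable. The upper local dimension is therefore at most $(1+\eps)(h+3\eps)/(\gamma_0-2\eps)$ almost everywhere. Let $\eps\to0$.

\emph{Step 5: conclusion.} By Theorem \ref{furst} and Proposition \ref{frost}, for $\mu$-almost every $z$ and every positive rational $s<\min\{d(z),h/2\gamma(z)\}$, the hypothesis of Step 1 holds in some window around $z$. For each $s$, the interiors of countably many such windows cover these points.

If $d(z)\gamma(z)<h$ we may take $2s>d(z)$, and Step 2 gives the absolute continuity in (b) and (c). Step 3 gives the lower bound in (a). The upper bound follows from Step 4, the continuity of $\gamma$, and the fact that a measure on $\K$ has upper local dimension at most $d$ almost everywhere. The local dimensions of $\vartheta\mu$ and $\mu$ agree $\vartheta\mu$-almost everywhere by the Besicovitch differentiation theorem, also when $\K=\R$. This proves (a). Finally, a measure on $\K$ is singular on the set where its local dimension is less than $d$. This completes the proof of (b) and (c). \epf

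\appendix

\section{Appendix}\label{appa}

\emph{Proof of Proposition \ref{basic}.} Take distinct $(a,b),(a',b')\in\Sigma$. A common fixed point $x$ of the two M\"obius maps satisfies $(b'-b)x=a-a'$ and $z=b+x+a/x$, so it exists for at most one $z$. One of the maps can interchange two points only if its trace vanishes, that is, if $z=b$ or $z=b'$.

If the group they generate is bounded, then $z$ lies on both segments $b+\sqrt a\,[-2,2]$ and $b'+\sqrt{a'}\,[-2,2]$. Either these meet in at most one point, or they are collinear. In the second case we may assume that $a,a'>0$ and that $b,b',z$ are real. A bounded subgroup of $PSL_2(\R)$ fixes a point of the upper half-plane, so this again happens for at most one $z$. A finite orbit with three or more points forces the group to be finite. Hence, outside a finite set $Z$, the group is unbounded and has no finite orbit. The transposed matrices generate a conjugate subgroup of $PGL_2(\C)$.

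If the group generated by $\Sigma$ preserves a circle, then $(\mathrm{tr}\,g)^2/\det g=(z-b)^2/a$ is real on $\Sigma$. The set of such $z$ consists of the axes and finitely many other points, which we add to $Z$.

(i) For $z_1\notin Z$, Furstenberg's theorem \cite[Theorem 4.28, Corollary 4.32]{BQ} says that $\gamma(z_1)>0$ and that $n^{-1}\E\log\|G_nv\|\to\gamma(z_1)$ uniformly in unit vectors $v$. Choose $p$ with $|\E\log\|G_pv\|-p\gamma(z_1)|<\eps p$ for all $v$. This inequality persists for $z$ near $z_1$. Azuma's inequality, applied to blocks of length $p$, gives (i) near $z_1$ and the continuity of $\gamma$. Compactness gives uniformity.

(ii), first bound. The product $\mathsf S_n=g_n\cdots g_1$ has the law of $G_n$. In orthonormal frames whose first vectors point along $\mathsf S_jv$, the matrices $g_j$ are triangular. Multiplying them gives
\[
\|\mathsf S_n\|\le C\|\mathsf S_nv\|\sum_{j=0}^n\|\mathsf S_jv\|^{-2}.
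\]
The terms with $j\le cL$ contribute at most $Ce^{L/2}$. By (i) the others contribute $O(1)$ outside probability $Ce^{-cL}$.

(iii) Let $p(G)$ be a unit top left singular vector of $G$. For unit $u,v$,
\begin{equation}\label{sing}
\chi(Gv,p(G))\le\frac1{\|G\|\,\|Gv\|},\qquad\|G^Tu\|\le\|G\|\,|u^Tp(G)|+1 .
\end{equation}
The first inequality gives $\chi(p(G_n),p(G_{n+1}))\le C\|G_n\|^{-2}$. With (i), this proves the convergence of $p(G_n)$ and $G_nv$ to $X$ at the stated rate, and hence continuity in probability. The second inequality and the first bound in (ii) for the transposed sequence give, as $n\to\infty$, $\PP(|u^TX|<r)\le Cr^c$, where $X$ is viewed as a unit vector. This is the bound for balls. It passes to the direction of $G_nv$ by the rate of convergence, and the second bound in (ii) then follows from the first.

(iv) The measure $\nu_z$ has no atoms, so distinct circles meet in null sets. If some circle had positive mass, the circles of maximal mass would form a finite non-empty family. By stationarity the group would permute this family. It cannot consist of one circle, since $z$ is off $Z$ and the axes. If it contained two, a subgroup of finite index would preserve both. That subgroup would preserve their intersection or, if they are disjoint, the pair of points symmetric with respect to both. The group would then have a finite orbit. Hence every circle is null. Uniformity follows from the weak continuity of $z\mapsto\nu_z$ and the compactness of the space of circles and points. \epf

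\section{Appendix}\label{appb}

\emph{The functions $\Xi$ in the proof of Proposition \ref{zoom}.} The estimates below are variants of Kaufman's proof of Marstrand's theorem. In each case we define a function $\Xi_0\ge0$ and bound its integral over $\cA$. Then $\Xi$ is $\Xi_0$ divided by that bound. The estimate $\Lip\Xi\le\delta^{-C}$ is immediate from the formulas, because $\theta$ and $\eta$ charge at most $\delta^{-C}$ cells of $\cD_m$ and are supported in $B(0,Q^3)$.

Put $\Pi_t=\theta*t\eta$ and
\[
K_t(v,u)=\iint\big(2-|v-v'+t(u-u')|/\delta\big)_+\,d\theta(v')\,d\eta(u')\ \ge\ \Pi_t(B(v+tu,\delta)).
\]
Let $r$ run over the numbers $2^j\delta\le4Q$, $j\ge0$. If $r/2<|u-u'|\le r$, the integrand vanishes unless $|v-v'|\le3Qr$ and $t$ lies in a ball of radius $4\delta/r$. If $|u-u'|\le\delta$, we bound the measure of the set of $t$ by $CQ^d$. Hence
\begin{equation}\label{K}
\int_\cA K_t(v,u)\,dt\le Q^C\sum_rr^s(\delta/r)^d\,\theta(B(v,3Qr)).
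\end{equation}

For (b), put $\kappa=1-s/d$ and
\[
\Xi_0(t)=\iint K_t(v,u)\,\theta(\cD_m(v))^{-\kappa}\,d\theta(v)\,d\eta(u).
\]
Summing over cells gives $\int\theta(B(v,3Qr))/\theta(\cD_m(v))\,d\theta(v)\le C(Qr/\delta)^d$. We have $r^s(\delta/r)^d=\delta^s(\delta/r)^{d\kappa}$ and $\theta(B)\le\theta(B)^\kappa$. So (\ref{K}) and Jensen's inequality yield
\[
\int_\cA\Xi_0\,dt\le Q^C\delta^s\sum_r\int\Big[\Big(\frac\delta r\Big)^d\frac{\theta(B(v,3Qr))}{\theta(\cD_m(v))}\Big]^\kappa d\theta(v)\le Q^C\delta^s .
\]
By Jensen's inequality again,
\[
H(\Pi_t;\cD_m)\ge-\iint\log K_t\,d\theta\,d\eta\ge\kappa H(\theta;\cD_m)-\log\Xi_0(t).
\]
Thus (b) holds when $\Xi(t)\le Q^3$.

For the second inequality in (c), take $\Xi_0=\iint K_t\,d\theta\,d\eta$. By (\ref{K}) its integral is at most $Q^C\sum_rr^{2s}(\delta/r)^d\le Q^C\delta^{2s}$, since $2s<d$.

For the first inequality in (c), take $\Xi_0(t)=\|\Pi_t*\psi_\delta\|_2^2$. The bounds on the masses of balls give $\int_{|\xi|\le R}|\hat\eta|^2\,d\xi\le Q^CR^{d-s}$ for $R\ge1$, and the same for $\theta$. The function $\hat\psi_\delta$ is bounded and supported in $1\le\delta|\xi|\le6$. For such $\xi$,
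\[
\int_\cA|\hat\eta(\bar t\xi)|^2\,dt\le|\xi|^{-d}\int_{|\xi'|\le Q|\xi|}|\hat\eta(\xi')|^2\,d\xi'\le Q^C\delta^s .
\]
By Plancherel's theorem, $\int_\cA\Xi_0\,dt\le Q^C\delta^{2s-d}$. Finally, $\Pi_t$ is supported in $B(0,2Q^3)$ and $\psi_1$ is a Schwartz function, so $\|\Pi_t*\psi_\delta\|_1\le Q^C\Xi_0(t)^{1/2}+O(\delta^2)$. \epf

\end{document}
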